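\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}

\title{A change of entropy forces metric chaos: Jakobson's theorem without transversality, and spike adding in neuron models with resets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth family of unimodal maps with nondegenerate critical point cannot change its topological entropy without being stochastic for a set of parameters of positive Lebesgue measure. No transversality, genericity, analyticity or condition on the Schwarzian derivative is assumed, and the dependence on the parameter need only be absolutely continuous. The same holds for multimodal maps if connections between distinct critical points occur at only countably many parameters. For adaptive integrate-and-fire neurons, it follows that every parameter path between bursts of $k\ge2$ and $k+1$ spikes meets metric chaos with positive probability, whatever the ratio of timescales. We also show that, for slow adaptation, the adaptation map fails to have negative Schwarzian derivative, and that in the exponential model chaotic and periodic attractors coexist in each of these transitions.
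\end{abstract}

\noindent\textbf{Key words.} interval maps, topological entropy, Collet--Eckmann condition, parameter exclusion, hybrid dynamical systems, spike adding, canards

\smallskip
\noindent\textbf{AMS subject classifications.} 37E05, 37D25, 37B40, 37G35, 34E17, 92C20

\section*{Introduction}

When a parameter of a bursting neuron is varied, the number of spikes per burst changes, and simulations often show irregular firing during the change. Adaptive integrate-and-fire models \cite{BG,TB} are a natural setting in which to study this phenomenon, because their spike patterns are governed by a unimodal map, the adaptation map. Rubin, Signerska-Rynkowska, Touboul and Vidal \cite{RSTV} constructed a period-incrementing cascade for this map when adaptation is slow, and proved that it is topologically chaotic. Topological chaos, however, may be confined to a set of measure zero. To explain the simulations one needs \emph{metric chaos}: an absolutely continuous invariant measure, for a set of parameters of positive measure. In \cite{RSTV} this is obtained under three unverified hypotheses: absence of periodic attractors at a suitable parameter, negative Schwarzian derivative, and transversality.

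The difficulty is not specific to neurons. Jakobson's theorem \cite{J} has many proofs and extensions \cite{BC,Ts,TTY,WY,GaoShen,Y}. They start from a map with an expanding critical orbit, and they assume, or verify in the family at hand, that the parameter moves this orbit transversally. Such a verification is possible for explicit maps, for instance the reduced Chialvo neuron \cite{LSB}, but it is hard for a return map of a nonlinear flow. The regular-or-stochastic theorems \cite{Ly2,ALM,AM1} cover nontrivial analytic families and generic smooth families of unimodal maps, but not an arbitrary smooth family. Nor can one simply transport a set of positive measure from one family to another, since the partition into conjugacy classes is not absolutely continuous \cite{AM2}.

In this paper we show that all these hypotheses can be replaced by a topological one: \emph{it suffices that the two ends of the family have different entropies}. Every route to topological chaos therefore passes through metric chaos. For a neuron, the hypothesis is checked by counting spikes at two parameter values.

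The proof borrows the regular intervals and the large deviation scheme of Yoccoz \cite{Y}, and the rescaling to quadratic maps that is familiar from homoclinic bifurcations \cite{PT}. The new step is the passage to parameter space. Without transversality, parameter intervals can be much longer than the corresponding phase intervals, so the usual upper bound on the excluded set is lost. We bound the \emph{retained} set from below instead. We build a probability on itineraries from phase space lengths alone, and show that most of it is dominated by Lebesgue measure on the parameters, as in the mass distribution principle.

For the neuron, a theorem of this kind is really needed. We show that, when adaptation is slow, the Schwarzian hypothesis of \cite{RSTV} is false, and periodic attractors can survive through the chaotic part of a transition. Both effects are due to canards. The role of canards in spike adding with resets was studied, for a piecewise linear model, by Desroches, Kowalczyk and Rodrigues \cite{DKR}.

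Section~\ref{sec:main} presents the setting and the results. Section~\ref{sec:window} extracts a nearly quadratic family from a change of entropy, and Section~\ref{sec:excl} carries out the parameter exclusion in that family. Section~\ref{sec:neuron} treats spike adding for arbitrary timescales. Section~\ref{sec:slow} is devoted to slow adaptation.

\section{Background and main results}\label{sec:main}

\subsection{The neuron model and its adaptation map}

The voltage $v$ and the adaptation variable $w$ obey
\begin{equation}\label{eq:model}
\dot v=F(v)-w+I,\qquad \dot w=\eps(bv-w).
\end{equation}
A spike is a blow-up of $v$. After a spike, $v$ is reset to $v_R$ and $w$ is increased by $d$. We write
\[
\Gamma(v)=F(v)+I,\qquad G(v)=\Gamma(v)-bv,\qquad w^*=\Gamma(v_R).
\]

\begin{assumption}\label{as:F}
$F$ is $C^3$ and strictly convex, $F(v)\to+\infty$ as $v\to-\infty$, and $F(v)\ge v^{\gamma}$ for some $\gamma>2$ and all large $v$.
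\end{assumption}

\begin{assumption}\label{as:P}
The parameters $(I,b,\eps,d,v_R)$ lie in the open set $\mathcal P$ where $b,\eps,d>0$ and $G>0$ on $\R$. The last condition says that \eqref{eq:model} has no equilibrium.
\end{assumption}

This setting follows \cite{RSTV}. It includes the exponential model $F(v)=e^v-v$ and the quartic model. The \emph{adaptation map} $\Phi$ sends $w$ to the value of the adaptation variable after the first reset of the solution starting at $(v_R,w)$. It is unimodal with maximum at $w^*$ (see \cite{TB} and Lemma~\ref{lem:Phi}). We code points to the left and right of $w^*$ by $\cL$ and $\cR$. The neuron \emph{fires regular bursts of $k$ spikes} if the itinerary of $\Phi(w^*)$ is $(\cR\cL^{k-1})^\infty$. This holds in the $k$-periodic windows of \cite[Section 3]{RSTV}.

\subsection{Paths of interval maps}

An \emph{admissible path} is a family $(f_t)_{t\in[0,1]}$ of $C^3$ maps of a compact interval $\cI$ into itself such that:
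\begin{itemize}
\item every critical point of every $f_t$ is interior and nondegenerate;
\item the $C^3$ norms are bounded, and $t\mapsto f_t$ is absolutely continuous for the $C^1$ norm;
\item only for countably many $t$ does the orbit of a critical point contain a different critical point.
\end{itemize}
The last condition is vacuous for unimodal maps.

\begin{definition}
A map $f$ is \emph{stochastic} if the restriction of an iterate of $f$ to some compact interval $J$ is affinely conjugate to a unimodal self-map $g$ with negative Schwarzian derivative, a repelling boundary fixed point, a nondegenerate critical point $0$, and
\begin{equation}\label{eq:CE}
\liminf_{n\to\infty}\tfrac1n\log|Dg^n(g(0))|>0 .
\end{equation}
\end{definition}

Here $Sg=g'''/g'-\frac32(g''/g')^2$ is the Schwarzian derivative, and \eqref{eq:CE} is the Collet--Eckmann condition. A stochastic map has an ergodic absolutely continuous invariant probability measure with positive Lyapunov exponent, which describes the distribution of almost every orbit starting in $J$ \cite{NvS,Ke}, \cite[Chapter V]{dMvS}. In particular it is metrically chaotic in the sense of \cite{RSTV}.

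We use the following classical facts about $C^3$ interval maps with nondegenerate critical points. A \emph{lap} is a maximal interval of monotonicity.
\begin{description}
\item[F1.] $\htop(f)$ is the exponential growth rate of the number of laps of $f^n$. It is continuous in the $C^2$ topology \cite{MS}.
\item[F2.] If $\htop(f)=\log s>0$, there are a continuous nondecreasing surjection $\pi:\cI\to[0,1]$ and a continuous piecewise linear map $\tau$ with slopes $\pm s$ such that $\pi\circ f=\tau\circ\pi$ \cite{MT}.
\item[F3.] All periodic orbits of sufficiently large period are repelling, that is, have multiplier of modulus greater than $1$ \cite[Theorem B]{MMS}.
\item[F4.] Let $f$ be unimodal with a maximum. Let $\vartheta_n=(-1)^j$, where $j$ counts the symbols $\cR$ among the first $n$ symbols of the itinerary of the critical value. Then $e^{-\htop(f)}$ is the least zero in $(0,1)$ of $\Delta(z)=\sum_{n\ge0}\vartheta_nz^n$, and $\htop(f)=0$ if there is no such zero \cite{MT}. (For a periodic critical point one uses the limit of the itineraries from the left.)
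\end{description}

\subsection{Summary of the main results}

\begin{theorem}[A change of entropy forces metric chaos]\label{thm:main}
Let $(f_t)$ be an admissible path with $\htop(f_0)\ne\htop(f_1)$. Then $f_t$ is stochastic for all $t$ in a Borel set of positive Lebesgue measure.
\end{theorem}

By restriction, such a set is present in every parameter interval on which the entropy is not constant.

\begin{remark}
Absolute continuity cannot be weakened to continuity. Hyperbolic parameters are dense in the family $a-x^2$, $0\le a\le2$ \cite{GS,Ly1}. Reparametrize this family by the measure of the hyperbolic parameters in $[0,a]$. The result is a continuous path from entropy $0$ to entropy $\log2$ on which almost every map is hyperbolic.
\end{remark}

\begin{theorem}[No spike adding without chaos]\label{thm:neuron}
Consider an absolutely continuous path in $\mathcal P$ along which $\htop(\Phi)$ is not constant. Then $\Phi$ is stochastic on a set of positive measure of this path. This applies whenever the neuron fires regular bursts of $k$ spikes at one end and of $k'>\max(k,2)$ spikes at the other.
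\end{theorem}

The path may vary any of the five parameters, and $\eps$ need not be small. For the last result we fix $F,I,b,d$ and let $\eps\to0$. Let $w_F=\Gamma(v_F)$ be the minimum of $\Gamma$, and define $v_k>v_F$ by $\Gamma(v_k)=w_F+kd$. In the singular limit, the transition from $k$ to $k+1$ spikes occurs at $v_R=v_k$ \cite[Section 2]{RSTV}.

\begin{theorem}[Slow adaptation]\label{thm:slow}
\begin{enumerate}
\item[(a)] Let $v_R>v_F$. For all small $\eps$, $S\Phi$ is positive somewhere in $(w^*,\Phi(w^*))$.
\item[(b)] Suppose either that $F(v)=e^v-v$, $I\ge0$ and $k\ge2$, or that $F'$ is convex and $k$ is large enough. For all small $\eps$, there is a set of positive measure of reset values $v_R=v_k+o(1)$ for which both of the following hold: $\Phi$ is stochastic, and every orbit starting in a certain nondegenerate interval converges to a periodic orbit with itinerary $(\cR\cL^{k-1})^\infty$.
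\end{enumerate}
\end{theorem}

\section{From a change of entropy to a nearly quadratic window}\label{sec:window}

In this section $(f_t)$ is an admissible path which is Lipschitz for the $C^1$ norm. By interpolation it is continuous for the $C^2$ norm. Its critical points $c(t)$ are Lipschitz functions of $t$.

\begin{definition}
An \emph{$\eta$-quadratic window} is a family of $C^3$ maps $g_t:[-3,3]\to\R$, indexed by a compact interval $\omega$ and Lipschitz in $t$ for the $C^1$ norm, such that, with $a(t)=g_t(0)$,
\[
g_t'(0)=0,\qquad \|g_t-(a(t)-x^2)\|_{C^3}\le\eta,\qquad a(\omega)\supset[1,3].
\]
\end{definition}

\begin{proposition}\label{prop:window}
Suppose $\htop(f_0)\neq\htop(f_1)$, and let $\eta>0$. There are an integer $q$, an interval $\omega\subset[0,1]$ and an $\eta$-quadratic window $(g_t)_{t\in\omega}$ such that each $g_t$ is affinely conjugate to a restriction of $f_t^q$.
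\end{proposition}

The proof has two steps: we locate a homoclinic bifurcation, and we rescale near it. Call $x$ a \emph{noncritical preimage} of $y$ if $f^j(x)=y$ and $Df^j(x)\ne0$ for some $j\ge0$. Repelling periodic points and noncritical preimages have continuations to nearby parameters.

\begin{lemma}\label{lem:homoclinic}
Suppose $\htop(f_0)\neq\htop(f_1)$. There are a parameter $t_1$, a critical point $c$ and a repelling periodic point $P$ of $f_{t_1}$, and $m\ge1$, such that:
\begin{enumerate}
\item[(i)] noncritical preimages of $c$ accumulate on $P$ from both sides;
\item[(ii)] $f_t^m(c(t))=P(t)$ holds at $t_1$, but not throughout any neighborhood of $t_1$;
\item[(iii)] none of the points $f_{t_1}^i(c)$, $0<i<m$, is critical.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: choice of a periodic point.} A real function takes only countably many values at its local minima. By F1, there is therefore a parameter $t_0$ which is not a local minimum of the entropy. The map $f=f_{t_0}$ has positive entropy $\log s$. Let $\pi,\tau$ be given by F2.

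We recall why some iterate of $\tau$ is mixing on an interval. Choose $N$ with $s^N>2$, and let $\delta$ be the least length of a lap of $\tau^N$. An interval shorter than $\delta$ is expanded by $\tau^N$ by a factor at least $s^N/2$. Hence every closed forward invariant set with nonempty interior contains an interval of length $\delta$, and Zorn's lemma gives a minimal such set. It is the closure of the orbit of any of its subintervals, so it is a finite union of intervals on which $\tau$ is transitive. A transitive interval map has dense periodic points, and its square is mixing on some invariant subinterval \cite[Chapter 2]{Ru}. We obtain a compact interval $X$ in which periodic points are dense and on which an iterate of $\tau$ is mixing. By the intermediate value theorem, the preimages of any interior point of $X$ are dense in $X$.

Choose periodic points $p,p'\in\operatorname{int}X$ on different orbits and with large periods, such that neither orbit is met by the orbit of $\pi(c)$ for any critical point $c$. Let $n$ be the period of $p$. Then $f^{2n}$ maps the interval $\pi^{-1}(p)$ into itself with positive derivative. If this interval were nondegenerate, it would contain a nonrepelling periodic point of period at least $n$, against F3. So $\pi^{-1}(p)=\{P\}$ and likewise $\pi^{-1}(p')=\{P'\}$, where $P,P'$ are repelling periodic points. Any point whose $\pi$-image is a preimage of $p$ or $p'$ is a preimage of $P$ or $P'$. All preimages of $P$ and $P'$ are noncritical, and both kinds accumulate on $P$ from both sides.

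Let $\nu$ be twice the period of $P$. Choose a compact neighborhood $Q\subset\pi^{-1}(X)$ of $P$, bounded by two preimages of $P'$, on which $Df^\nu>1$. Choose preimages $z_-<P<z_+$ of $P$ in its interior. This configuration persists for $t$ in an interval $U\ni t_0$, open in $[0,1]$.

For $t\in U$, property (i) holds as soon as $c(t)$ has one noncritical preimage in $Q(t)$. Indeed, pulling it back by $f_t^\nu|_{Q(t)}$ gives noncritical preimages converging to $P(t)$. Hence there are some near $z_-(t)$ and near $z_+(t)$, and these can be pulled back in turn.

\emph{Step 2: a preimage of $P$ becomes critical.} Suppose that for all $t\in U$ and all $n$, every solution $x\in Q(t)$ of $f_t^n(x)=P(t)$ has $Df_t^n(x)\ne0$. No solution lies on $\partial Q(t)$. Thus each solution at $t_0$ continues over all of $U$, and keeps its itinerary with respect to the critical points.

The $\pi$-image of a lap of $f^j$ has length at most $s^{-j}$. So at least $|\pi(Q)|s^j$ laps meet $Q$ in a set with nondegenerate $\pi$-image, and each of these sets contains a preimage of $P$. These preimages have different itineraries of length $j$. Therefore $f_t^j$ has at least $|\pi(Q)|s^j$ laps for every $t\in U$. By F1, $t_0$ is a local minimum of the entropy, a contradiction.

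Hence, for some $n$, the set of $t\in U$ such that $P(t)$ is a critical value of $f_t^n|_{Q(t)}$ is nonempty. It is closed in $U$ and does not contain $t_0$. Let $t_1$ be its first element on one side of $t_0$, let $x\in\operatorname{int}Q(t_1)$ be the corresponding critical point of $f^n_{t_1}$, and let $c=f_{t_1}^j(x)$ be the first critical point on the orbit of $x$. Then $x$ continues as a noncritical preimage of $c(t)$ in $Q(t)$. So (i) holds for all $t$ near $t_1$, and (ii) holds with $m=n-j$ by the choice of $t_1$. Since $c$ lands on a repelling orbit, it is not periodic. In the unimodal case this gives (iii).

\emph{Step 3: avoiding the other critical points.} Work in a small neighborhood of $t_1$. Let $Z$ be the set of $t$ for which one of the points $f_t^i(c(t))$, $0<i<m$, is critical. It is closed, and it is countable by admissibility. Let $B$ be the set of $t$ for which there is $i\ge0$ such that (ii) holds at $t$ with $m+i$ in place of $m$, and $Df_t^i(f_t^m(c(t)))\neq0$. Then $t_1\in B$.

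The set $B$ has no isolated point. Indeed, near a parameter of $B$ the point $f_t^{m+i}(c(t))$ moves away from $P(t)$, so it crosses one of the pullbacks of $z_\pm(t)$ that accumulate on $P(t)$. The first parameter of such a crossing belongs to $B$. By Baire's theorem the closure of $B$ is uncountable, so $B\not\subset Z$. Any parameter in $B\setminus Z$ satisfies (i)--(iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Take $t_1,c,P,m$ from Lemma~\ref{lem:homoclinic}, and translate coordinates so that $c(t)=0$. Put $H_t=f_t^m$. By (iii), $H_{t_1}''(0)\neq0$. By (ii) there is $t_2$, as close to $t_1$ as we wish, with $H_{t_2}(0)\ne P(t_2)$; say $H_{t_2}(0)>P(t_2)$. We restrict $t$ to the segment between $t_1$ and $t_2$, and arrange that $|H_t''(0)/H_{t_1}''(0)-1|<\eta/100$ there.

By (i), a fixed iterate $f_t^j$ maps an interval slightly to the right of $P(t)$ diffeomorphically onto a fixed interval $[-r,r]$. Pull it back $n$ times by the contracting inverse branch of $f_t^\nu$ at $P(t)$, where $\nu$ is twice the period. We get an interval $B_n(t)$ and a diffeomorphism $\Psi_t=f_t^{n\nu+j}:B_n(t)\to[-r,r]$. As $n\to\infty$, $B_n(t)$ shrinks to $P(t)$ uniformly. The chain rules for $f''/f'$ and $Sf$ produce geometric series, and give
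\begin{equation}\label{eq:Psi}
|\Psi_t''|\le C|\Psi_t'|^2,\qquad|\Psi_t'''|\le C|\Psi_t'|^3,
\end{equation}
with $C$ independent of $n$ and $t$. In particular $\Psi_t$ has uniformly bounded distortion.

For large $n$, the point $H_t(0)$ is to the left of $B_n(t)$ at $t_1$ and to its right at $t_2$. So there is an interval $\omega$ which $t\mapsto\Psi_t(H_t(0))$ maps onto $[-r/2,r/2]$. On $\omega$ define
\[
\kappa=\kappa(t)=-\tfrac12H_{t_1}''(0)\,\Psi_t'(H_t(0)),\qquad g_t(x)=\kappa\,\Psi_t\big(H_t(x/\kappa)\big).
\]
The function $\kappa$ is Lipschitz and has constant sign, and $|\kappa|\to\infty$ uniformly with $n$. Thus $g_t(0)$ takes every value in $[1,3]$.

For $|x|\le3$ we have $H_t(x/\kappa)-H_t(0)=O(\kappa^{-2})$, while the distance from $H_t(0)$ to $\partial B_n(t)$ is of order $1/|\kappa|$. So $g_t$ is well defined, and it is Lipschitz in $t$ for the $C^1$ norm. Also $H_t'(x/\kappa)=O(1/\kappa)$, and \eqref{eq:Psi} gives
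\begin{align*}
g_t''&=\kappa^{-1}\big(\Psi_t''H_t'^2+\Psi_t'H_t''\big)=-2H_t''(0)/H_{t_1}''(0)+O(1/\kappa),\\
g_t'''&=\kappa^{-2}\big(\Psi_t'''H_t'^3+3\Psi_t''H_t'H_t''+\Psi_t'H_t'''\big)=O(1/\kappa).
\end{align*}
Since $g_t'(0)=0$, this is an $\eta$-quadratic window for large $n$.
\end{proof}

\section{Parameter exclusion without transversality}\label{sec:excl}

The function $a(t)$ in a window need not be monotone. Moreover, the error term $g_t-(a(t)-x^2)$ may move much faster than $a(t)$, so no transversality is available. The following result nevertheless holds.

\begin{proposition}\label{prop:excl}
There is $\eta>0$ such that, in every $\eta$-quadratic window, $g_t$ is stochastic for all $t$ in a Borel set of positive measure.
\end{proposition}

We first estimate return times for a single map. We then define a random walk on parameter intervals, and finally compare its law with Lebesgue measure.

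\subsection{Regular intervals}\label{ssec:reg}

Let $\cU$ be a small $C^3$ neighborhood of $2-x^2$ among maps on $[-3,3]$ with $g'(0)=0$. In Sections~\ref{ssec:reg} and \ref{ssec:tail}, constants $C$ depend only on $\cU$. For $g\in\cU$, with $a=g(0)$ and $\Lambda=7$, we have
\[
Sg<0,\qquad |x|\le|g'(x)|\le\Lambda,\qquad x^2/2\le a-g(x)\le2x^2 .
\]
Let $\alpha\approx1$ and $\beta\approx-2$ be the fixed points, and $\alpha'\approx-1$ and $\beta'\approx2$ their other preimages. Let $\phi_-:[\beta,a]\to[\beta,0]$ and $\phi_+:[\beta,a]\to[0,\beta']$ be the inverse branches. Set
\[
A=(\alpha',\alpha),\qquad A^+=(-\tfrac32,\tfrac32),\qquad \hat A=(\phi_-(\alpha'),\phi_+(\alpha'))\approx(-\sqrt3,\sqrt3).
\]
Assume $a<\beta'$, so that $[\beta,\beta']$ is invariant. Following \cite{Y}, an open interval $J$ is \emph{regular of order $n\ge1$} if $g^n$ maps an interval $\hat J\supset J$ diffeomorphically onto $\hat A$, with $g^n(J)=A$. Let $J^+\subset\hat J$ be the preimage of $A^+$.

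By the Koebe principle \cite[Section IV.1]{dMvS}, the distortion of $g^n$ on the preimage of $[-1.6,1.6]$ in $\hat J$ is bounded by a uniform constant $K$. Consequently $|J^+|\le C|J|$, and $J^+$ contains the $\delta_*|J|$-neighborhood of $J$ for a uniform $\delta_*\in(0,\frac12]$. We need three elementary properties.

\begin{description}
\item[R1.] Two regular intervals are disjoint or nested, and the smaller of two nested ones has the larger order. A regular interval is contained in $A$ or disjoint from it. This holds because $0\in A$ and the orbit of $\partial A$ never enters $A$.

\item[R2.] Let $J'\subset A$ be regular of order $n'$. Then $n'\ge2$, since $g(A)\cap A=\emptyset$. So $\hat J'$ contains neither $0$ nor its preimages, which are close to $\pm\sqrt2$, and hence $\hat J'\subset A^+$. If $J$ is regular of order $n$, it follows that
\[
J*J':=(g^n|_J)^{-1}(J')
\]
is regular of order $n+n'$, with extension contained in $J^+$. Since $0\notin J'$,
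\[
K^{-1}\Lambda^{-n'}|J|\le|J*J'|\le\sigma|J|,\qquad \sigma:=1-1/(3K).
\]

\item[R3.] The intervals $D_n=\phi_+\phi_-^{n-1}(A)$, $n\ge1$, are regular of order $n$. Up to endpoints, they tile $(\alpha,\beta')$ from left to right, and $\sup\hat D_n=\sup D_{n+1}$. Since $g'(\beta)\approx4$, we have $\beta'-\inf D_n\le C3^{-n}$ and $|D_n|\le C|D_{n+1}|$.
\end{description}

\subsection{Return times}\label{ssec:tail}

For $x\in\hat A$, let $R(x)$ be the least order of a regular interval containing $x$, with $R(x)=\infty$ if there is none. Note that $R=1$ on $\hat A\setminus\overline A=\phi_-(A)\cup\phi_+(A)$. Put $T(x)=g^{R(x)}(x)$ and $R_j=\sum_{i<j}R\circ T^i$, the sum being infinite if one of its terms is.

The next lemma is a variant of Yoccoz's estimate for strongly regular maps.

\begin{lemma}\label{lem:tail}
There is a constant $C_0$, depending only on $\cU$, with the following property. Let $\lambda\in(0,1]$, $\theta=\lambda/4$, and let $M$ be large in terms of $\lambda$. Suppose that
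\[
a\in V_k\subset\dots\subset V_0=D_M,
\]
where $V_i$ is regular of order $p_i$, with $|V_i|\le e^{-\lambda p_i}$ and $0<p_{i+1}-p_i\le\sqrt{p_i}$. Then
\[
\int_A\min(R,p_k)\le C_0,\qquad\int_Ae^{\theta\min(R,p_k)}\le C_0 .
\]
\end{lemma}

It matters that $C_0$ does not depend on $\lambda$.

\begin{proof}
Let $A_0$ be the set of $x\in A$ with $g(x)\in D_n$ for some $n\le M-2$. For such $n$, R3 shows that $\hat D_n$ lies to the left of $a$. Thus $R(x)\le n+1$, and also $|x|\le C3^{-n/2}$. Since $e^{1/4}<\sqrt3$, we get $\int_{A_0}e^{R/4}\le C_1$ for a uniform $C_1\ge1$. Set $C_0=4C_1+1$. As $r\le e^{\theta r}/\theta$, it suffices to prove that
\begin{equation}\label{eq:boot}
\int_{A\setminus A_0}e^{\theta\min(R,N)}\le\theta\qquad(0\le N\le p_k).
\end{equation}
For $N=0$ this holds because $|A\setminus A_0|\le C3^{-M/2}$. Assume it for $N-1$, so that $\int_Ae^{\theta\min(R,N-1)}\le C_0$. The set $\{R_j<\infty\}$ is a disjoint union of regular intervals, on each of which $R_j$ is constant and $T^j$ maps onto $A$ with distortion at most $K$. Induction on $j$ therefore gives
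\begin{equation}\label{eq:Rj}
\int_{\hat A}e^{\theta\min(R_j,N-1)}\le C^j .
\end{equation}

For a regular interval $V$ of order $p$ and $\delta\in(0,\frac12]$, define
\[
X(V,\delta)=\{x\in A:\ g(x)\in V^+,\ a-g(x)\ge\delta|V|\}.
\]
Take $x$ in this set, and let $y=g^{p+1}(x)\in A^+$ and $j=\lceil C_2\log(1/\delta)\rceil$. If $R_j(y)<\infty$, then $y$ lies in a regular interval $J$ of order $R_j(y)$, and $|\hat J|\le C\sigma^j$ by R2. If the constant $C_2$ is large enough, then $\hat J\subset[-1.6,1.6]$, and the pullback of $\hat J$ by $g^p|_{\hat V}$ is shorter than $\delta|V|$. This pullback contains $g(x)$, so it lies to the left of $a$ and can be pulled back once more. Hence $R(x)\le p+1+R_j(y)$. In all cases,
\[
\min(R(x),N)\le p+1+\min(R_j(y),N-1).
\]
The map $x\mapsto y$ is at most two-to-one on $X(V,\delta)$, and $|dy/dx|\ge|x|/(K|V|)\ge C^{-1}(\delta/|V|)^{1/2}$. With \eqref{eq:Rj} we obtain
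\begin{equation}\label{eq:X}
\int_{X(V,\delta)}e^{\theta\min(R,N)}\le Ce^{\theta p}|V|^{1/2}\delta^{-C}.
\end{equation}

Apart from finitely many points, each $x\in A\setminus A_0$ has $g(x)\in D_{M-1}\cup D_M$. There are three cases.
\begin{itemize}
\item If $a-g(x)\ge\delta_*|V_0|$, then $x\in X(D_{M-1},1/C)\cup X(D_M,1/C)$.
\item If $\delta_*|V_{i+1}|\le a-g(x)<\delta_*|V_i|$ for some $i<k$, then $x\in X(V_i,\delta_i)$, where $\delta_i=\delta_*|V_{i+1}|/|V_i|\ge C^{-1}\Lambda^{-\sqrt{p_i}}$.
\item The remaining points have measure at most $C|V_k|^{1/2}$, and there the integrand is at most $e^{\theta p_k}$.
\end{itemize}
By \eqref{eq:X}, the integral in \eqref{eq:boot} is at most $C\sum_{p\ge M-1}e^{-\lambda p/4+C\sqrt p}$. This is less than $\theta$ for $M$ large in terms of $\lambda$.
\end{proof}

\subsection{A random walk on parameter intervals}

We fix the constants in the order
\[
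L=2KC_0,\qquad\lambda=\min\{\tfrac12,\ L^{-1}\log(1/\sigma)\},\qquad\theta=\lambda/4,
\]
and choose $M$ large afterwards.

For $a-x^2$, the difference $a-\beta'$ has the sign of $a-2$ when $a$ is near $2$. So if $\eta$ is small enough, every $\eta$-quadratic window has a subinterval on which $g_t\in\cU$, with $a<\beta'$ at one end and $a>\beta'$ at the other. We restrict the window to this subinterval.

Let $V(t)$ be an open interval depending continuously on $t$. We say that \emph{$a$ crosses $V$} on an open parameter interval if $a(t)\in V(t)$ there, and the relative position $(a-\inf V)/|V|$ tends to $0$ at one end and to $1$ at the other. Suppose this holds, and that $V'(t)\subset V(t)$ is continuous with $|V'|/|V|$ bounded below. By the intermediate value theorem, $a$ then crosses $V'$ on some subinterval.

We construct a tree. A node $W$ of depth $k$ consists of an open parameter interval $\omega_W$, an arbitrary marked point $t_W\in\omega_W$, and regular intervals $D_M=V_0(t)\supset\dots\supset V_k(t)$ for $t\in\omega_W$. Each $V_i(t)$ is the image of $A(t)$ under a composition of $p_i$ inverse branches whose signs do not depend on $t$. We require that $a$ crosses $V_k$ on $\omega_W$, and that
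\begin{equation}\label{eq:rules}
|V_{i+1}|\le\sigma|V_i|,\qquad p_{i+1}-p_i\le\sqrt{p_i},\qquad p_i\le2M+Li .
\end{equation}
For large $M$ these conditions imply
\begin{equation}\label{eq:size}
|V_i|\le e^{-M}\sigma^i\le e^{-\lambda p_i},
\end{equation}
so Lemma~\ref{lem:tail} applies at every node. The root is an interval on which $a$ crosses $D_M$. It exists for large $M$ by R3.

\emph{Children.} Let $W$ have depth $k$. At the parameter $t_W$, consider the maximal regular intervals $J\subset A$ whose order $r$ satisfies
\begin{equation}\label{eq:child}
r\le\sqrt{p_k},\qquad p_k+r\le2M+L(k+1).
\end{equation}
We claim that they continue as regular intervals over $\omega_W$. Let $\hat A_0=\hat A,\hat A_1,\dots,\hat A_r=\hat J$ be the successive pullbacks that define $\hat J$. If $\sup\hat A_i(t)=a(t)$ for some $i<r$ and $t\in\omega_W$, then $g_t^i(a)\in\partial\hat A$. This forces $g_t^{p_k}(a)\in\partial A$, contradicting $a\in V_k$. By connectedness and induction on $i$, we have $\sup\hat A_i(t)<a(t)$ on all of $\omega_W$, which proves the claim.

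By R1 and continuity, the intervals $J(t)$ remain pairwise disjoint and contained in $A(t)$. To each we attach a child of $W$, by setting $V_{k+1}=V_k*J$ and choosing one subinterval of $\omega_W$ on which $a$ crosses $V_{k+1}$. The parameter intervals of different nodes of the same depth are disjoint. Note that $V_{k+1}(t)$ is defined, and satisfies \eqref{eq:size}, on the whole of $\omega_W$.

\emph{The walk.} Start at the root. At a node $W$ of depth $k$, use the map $g=g_{t_W}$, pick $x$ uniformly in $V_k(t_W)$, and put $r_{k+1}=\min(R(g^{p_k}(x)),p_k)$. If $r_{k+1}$ satisfies \eqref{eq:child}, move to the child whose interval $V_{k+1}(t_W)$ contains $x$. Otherwise stop, and set all later $r_i$ equal to $0$. The transition probability to a child is
\begin{equation}\label{eq:trans}
|V_{k+1}(t_W)|/|V_k(t_W)|\le\sigma .
\end{equation}
Let $\mathbb P(W)$ be the probability of visiting $W$.

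Call a node of depth $k$ \emph{long} if $|\omega_W|>\sigma^{k/2}$. Given $k_0$, call a node \emph{good} if the branch from the root to it, ends included, contains no long node of depth at least $k_0$.

\begin{lemma}\label{lem:survive}
If $M$ and then $k_0$ are chosen large enough, the good nodes of each depth have total probability at least $1/2$.
\end{lemma}

\begin{proof}
The point $g^{p_k}(x)$ has density at most $K$ on $A$. By Lemma~\ref{lem:tail}, conditionally on the past,
\[
\mathbb E\,r_{k+1}\le L/2,\qquad\mathbb E\,e^{\theta r_{k+1}}\le L/2 .
\]
Since $p_k\ge M+k$, the first inequality in \eqref{eq:child} fails at some step with probability at most $L\sum_{k\ge0}e^{-\theta\sqrt{M+k}}$.

For $0<\theta'\le\theta/2$, Taylor's formula gives $\mathbb E\,e^{\theta'r_{k+1}}\le1+\theta'L/2+C(\theta,L)\theta'^2$. This is at most $e^{\theta'L}$ for some $\theta'>0$ independent of $M$. Thus $\exp(\theta'\sum_{i\le k}(r_i-L))$ is a supermartingale. The second inequality in \eqref{eq:child} fails only if $\sum_{i\le k+1}(r_i-L)>M$. By the maximal inequality, this happens at some step with probability at most $e^{-\theta'M}$. For large $M$, the walk therefore continues forever with probability at least $3/4$.

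By disjointness there are at most $|\omega|\sigma^{-k/2}$ long nodes of depth $k$. By \eqref{eq:trans}, each has probability at most $\sigma^k$. It remains to choose $k_0$ with $|\omega|\sum_{k\ge k_0}\sigma^{k/2}\le1/4$.
\end{proof}

The count of long nodes is what replaces transversality. A family may linger in some nodes, but it has too little length to linger in most of them.

\subsection{From probability to Lebesgue measure}

From now on, constants may also depend on $M$, $k_0$ and the window, but not on the node.

\begin{lemma}\label{lem:motion}
Let $V_k(t)$ be the last interval of a node of depth $k\ge1$, and let $t$ range over the parameter interval of its parent. Then:
\begin{enumerate}
\item[(i)] $|Dg_t^n(x)|\ge C^{-1}e^{\lambda n}\Lambda^{-\sqrt n}$ for $x\in V_k(t)$ and $0\le n\le p_k$;
\item[(ii)] the endpoints of $V_k(t)$ are $C$-Lipschitz in $t$;
\item[(iii)] $\log|V_k(t)|$ is Lipschitz in $t$, with constant at most $e^{C\sqrt k}$.
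\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=p_k$ and $x_n=g_t^n(x)$. If $p_i<n\le p_{i+1}$, then \eqref{eq:size} and bounded distortion give $|Dg_t^{p_{i+1}}(x)|\ge e^{\lambda n}/K$. The last $p_{i+1}-n\le\sqrt n$ factors are each at most $\Lambda$. This proves (i), the times $n\le M$ being absorbed in $C$.

Similarly, given $0\le n<n'\le p$, enlarge $[n,n']$ to the smallest interval $[n_1,n_2]$ with endpoints in $\{0,p_0,\dots,p_k\}$. Each end moves by at most $\max(M,\sqrt p)$. The point $x_{n_1}$ lies in a regular interval of order $n_2-n_1$, so $|Dg_t^{n_2-n_1}(x_{n_1})|\ge1/(6K)$. Hence
\begin{equation}\label{eq:segments}
|Dg_t^{n'-n}(x_n)|\ge C^{-1}\Lambda^{-2\sqrt p}.
\end{equation}

Fix $\xi\in[0,1]$, and let $x(t)\in\overline{V_k(t)}$ be the point with $x_p=(1-\xi)\alpha'+\xi\alpha$. All $x_n(t)$ are locally Lipschitz. For almost every $t$ we have $|\dot x_p|\le C$ and $|\dot x_{n+1}-g_t'(x_n)\dot x_n|\le C$. Solving backwards,
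\[
|\dot x_n|\le C\sum_{n<n'\le p}|Dg_t^{n'-n}(x_n)|^{-1}.
\]
For $n=0$ the sum is bounded by (i), which proves (ii). For general $n$, \eqref{eq:segments} gives $|\dot x_n|\le Cp\Lambda^{2\sqrt p}$.

The function $t\mapsto g_t'(x_n(t))$ has derivative at most $C(1+|\dot x_n|)$ in modulus, and by \eqref{eq:segments} it is at least $C^{-1}\Lambda^{-2\sqrt p}$ in modulus. So $\log|Dg_t^p(x(t))|$ is Lipschitz with constant $Cp^2\Lambda^{4\sqrt p}$, uniformly in $\xi$. Since $|V_k|=|A|\int_0^1|Dg_t^p(x)|^{-1}d\xi$ and $p\le2M+Lk$, (iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:excl}]
Let $W$ be a good node of depth $k\ge1$. Let $t_0,\dots,t_{k-1}$ be the marked points of its ancestors, and let $t_k$ be any point of $\omega_W$. By \eqref{eq:trans},
\[
\mathbb P(W)=\prod_{i=1}^k\frac{|V_i(t_{i-1})|}{|V_{i-1}(t_{i-1})|}=\frac{|V_k(t_k)|}{|V_0(t_0)|}\prod_{i=1}^k\frac{|V_i(t_{i-1})|}{|V_i(t_i)|}.
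\]
In the last product, the factors with $i\le k_0$ are bounded, because $\Lambda^{-p_i}\le|V_i|\le1$. For $i>k_0$, both $t_{i-1}$ and $t_i$ lie in the parameter interval of the ancestor of depth $i-1$, which is not long. By Lemma~\ref{lem:motion}(iii), the $i$th factor is at most $\exp(e^{C\sqrt i}\sigma^{(i-1)/2})$. The product of these bounds converges, so
\[
\mathbb P(W)\le C\inf_{t\in\omega_W}|V_k(t)| .
\]
By Lemma~\ref{lem:motion}(ii), the function $a(t)-\inf V_k(t)$ is $C$-Lipschitz. Since $a$ crosses $V_k$ on $\omega_W$, the oscillation of this function is at least $\inf_{\omega_W}|V_k|$. We conclude that
\[
\mathbb P(W)\le C|\omega_W| .
\]

Let $E_k$ be the union of the intervals $\omega_W$ over the good nodes of depth $k$. These sets decrease, and $|E_k|\ge1/(2C)$ by Lemma~\ref{lem:survive}. So $E=\bigcap_kE_k$ has positive measure. For $t\in E$, Lemma~\ref{lem:motion}(i) applies to $x=a(t)$ for every $n$, and gives \eqref{eq:CE}. Thus $g_t$, restricted to $[\beta,\beta']$, is stochastic.
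\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell(t)$ be the $C^1$ length of the path up to time $t$. Then $f_t=\tilde f_{\ell(t)}$, where $\tilde f$ is a Lipschitz path which is admissible up to a linear change of parameter. By Propositions~\ref{prop:window} and \ref{prop:excl}, $\tilde f$ is stochastic on a Borel set $E$ of positive measure. The function $\ell$ is absolutely continuous, so it maps null sets to null sets. Hence $\ell^{-1}(E)$ has positive measure.
\end{proof}

\section{Metric chaos at spike-adding transitions}\label{sec:neuron}

To apply Theorem~\ref{thm:main}, we need joint regularity of $\Phi$ and nondegeneracy of its critical point on all of $\mathcal P$. Nondegeneracy was proved in \cite[Section 4.1]{RSTV} when $F'(v_R)>\eps$. The following argument covers all parameters. Along solutions of \eqref{eq:model}, the variables $y=\dot v=\Gamma(v)-w$ and $z=w-\eps v$ satisfy
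\begin{equation}\label{eq:yz}
\dot y=(F'(v)-\eps)y+\eps G(v),\qquad\dot z=-\eps G(v),\qquad y=\Gamma(v)-\eps v-z .
\end{equation}
Note that $\min G>0$.

\begin{lemma}\label{lem:Phi}
The map $\Phi$ is jointly $C^3$ on $\R\times\mathcal P$, and $\Phi'(w)=(w^*-w)E(w)$ with $E$ continuous and positive. For every compact subset of $\mathcal P$, there is a compact interval which contains $w^*$ in its interior and is mapped into itself by $\Phi$, for all parameters in that subset.
\end{lemma}

\begin{proof}
By \eqref{eq:yz}, $y$ vanishes at most once, and it is positive afterwards. As long as $y\le0$, we have $v\le v_R$ and $\Gamma(v)\le w\le w(0)$. The solution is then confined to a compact set, while $z$ decreases at a rate at least $\eps\min G$. So this phase is finite.

Afterwards $v$ increases. It cannot remain bounded, since $y$ would then tend to infinity. For large $v$ we have $y\ge\Gamma(v)-\eps v-z(0)\ge F(v)/2$. Hence $v$ blows up in finite time, and $dz/dv=-\eps G/y$ is bounded. Thus $w=O(v)$, and
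\begin{equation}\label{eq:tail}
\frac{dw}{dv}=\frac{\eps(bv-w)}{\Gamma(v)-w}=O\Big(\frac v{F(v)}\Big)
\end{equation}
is integrable at infinity. The same bound holds, locally uniformly, for all partial derivatives of the right-hand side with respect to $(w,I,b,\eps)$. So for a large fixed $\bar v$, the value of $w$ at the spike is a smooth function of its value at $v=\bar v$ and of the parameters, with positive derivative in $w$.

The solution meets $\{v=\bar v\}$ transversally, at a time $T$. The passage from the reset line to this section is therefore $C^3$. By Liouville's formula, its derivative is
\[
\frac{y(0)}{y(T)}\exp\int_0^T(F'(v)-\eps)\,dt,\qquad\text{where }y(0)=w^*-w .
\]
This proves the first statement.

If $w\le bv_R$, then $y>0$ and $w\le bv$ along the whole solution, so $\Phi(w)\ge w+d$. Given a compact set of parameters, choose $w_2$ larger than all values of $w^*$ and $\Phi(w^*)$, and then $w_1$ smaller than all values of $bv_R$ and $\Phi(w_2)$. The interval $[w_1,w_2]$ has the required properties.
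\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neuron}]
By Lemma~\ref{lem:Phi}, $w^*$ is the only critical point and $\Phi''(w^*)=-E(w^*)<0$. The adaptation maps along the path therefore form an admissible path, and Theorem~\ref{thm:main} applies.

For the itinerary $(\cR\cL^{k-1})^\infty$, the series in F4 is
\[
\Delta(z)=\frac{1-z-\dots-z^{k-1}}{1+z^k}.
\]
So the entropy is $0$ for $k\le2$. For $k\ge3$ it is $-\log z_k$, where $z_k\in(0,1)$ solves
\begin{equation}\label{eq:zk}
z+\dots+z^{k-1}=1 .
\end{equation}
These values are positive and strictly increasing in $k$.
\end{proof}

\section{Canards and coexistence for slow adaptation}\label{sec:slow}

\subsection{Exponential estimates}

Fix $F,I,b,d$, and let $v_R$ vary in a compact subset of $(v_F,\infty)$. For $h\ge w_F$, let $v_-(h)\le v_F\le v_+(h)$ be the solutions of $\Gamma(v)=h$. With $\rho=|F'|/G$, define the slow divergence integrals \cite{DR}
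\[
S_-(h)=\int_{w_F}^h\rho(v_-(s))\,ds,\qquad S_+(h)=\int_{\min(h,w^*)}^{w^*}\rho(v_+(s))\,ds .
\]
They measure contraction along the attracting branch of the nullcline and expansion along the repelling one.

We label orbits by their turning point $(u,\Gamma(u))$, $u\le v_R$. Let $w_-(u)$ be the value of $w$ at which the orbit leaves the reset line before turning, and $w_+(u)$ its value at the spike. The backward orbit does reach the reset line, since otherwise \eqref{eq:yz} would give $y\to-\infty$ with $v$ bounded. Thus $w_-$ is a decreasing bijection from $(-\infty,v_R]$ onto $[w^*,\infty)$, and
\[
\Phi(w_-(u))=w_+(u)+d .
\]

\begin{lemma}\label{lem:canard}
As $\eps\to0$, uniformly for bounded $u\le v_R$,
\[
w_-(u)\to\max(\Gamma(u),w^*),\qquad w_+(u)\to\Gamma(\max(u,v_F)).
\]
Moreover, uniformly on compact subsets of $\{u<v_R\}$,
\[
\eps\log(-w_-'(u))\to-S_+(\Gamma(u)),\qquad\eps\log w_+'(u)\to-S_-\big(\Gamma(\min(u,v_F))\big).
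\]
Finally, on compact subsets of $\{w<w^*\}$, $\Phi(w)=w+d+O(\eps)$ and $\Phi'(w)=1+O(\eps)$.
\end{lemma}

\begin{proof}
The last statement follows from \eqref{eq:tail} and its variational equation, since the denominator stays away from zero. For the same reason, we may replace $w_+$ by the value of $w$ on a section $\{v=\bar v\}$, with $\bar v$ large and fixed.

The parts of the orbit before and after the turning point are graphs $z=z_-(v)$ and $z=z_+(v)$ over $v\ge u$, with $dz/dv=-\eps G/y$. Let $m(v)$ be the minimum of $\Gamma(s)-\eps s$ over $s\in[u,v]$. Since $z_+$ decreases and $y\ge0$ on it, we have $z_+\le m$. Wherever $m-z_+\ge\sqrt\eps$, we have $y\ge\sqrt\eps$ and hence $(m-z_+)'\le C\sqrt\eps$. Together with the symmetric argument for $z_-$, this gives
\begin{equation}\label{eq:shape}
z_+(v)=\min_{[u,v]}\Gamma+O(\sqrt\eps),\qquad z_-(v)=\max_{[u,v]}\Gamma+O(\sqrt\eps).
\end{equation}
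The first statement follows.

Put $\chi=(F'-\eps)/G$. Liouville's formula and $dt=-dz/(\eps G)$ yield
\[
-w_-'(u)=\frac{\eps G(u)}{w_-(u)-w^*}\exp\Big(-\frac1\eps\int_u^{v_R}\chi\,dz_-\Big),\qquad
w_+'(u)=\frac{\eps G(u)}{y(\bar v)}\exp\Big(\frac1\eps\int_u^{\bar v}\chi\,dz_+\Big).
\]
Before the turning point, $d|y|/dv=\eps G/|y|-F'+\eps$, which is at least $1$ while $|y|\le\eps/C$. So $w_-(u)-w^*\ge\eps/C$, and both prefactors lie between $\eps/C$ and $C$. After an integration by parts, \eqref{eq:shape} allows us to replace $z_\pm$ by their limits in the integrals, with error $O(\sqrt\eps)$. The resulting integrals are $S_+(\Gamma(u))$ and $-S_-(\Gamma(\min(u,v_F)))$.
\end{proof}

Let $w_c=w_-(v_F)$, and write $x\approx e^{-s/\eps}$ if $x>0$ and $\eps\log x\to-s$. Integrating the estimate for $w_-'$ gives, for fixed $h\in(w_F,w^*)$,
\begin{equation}\label{eq:dist}
w_c-w_-(v_+(h))\approx e^{-S_+(h)/\eps},\qquad w_-(v_-(h))-w_c\approx e^{-S_+(h)/\eps}.
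\end{equation}

\subsection{The sign of the Schwarzian derivative}

\begin{proof}[Proof of Theorem~\ref{thm:slow}(a)]
If $S\Phi\le0$ on $(w^*,\Phi(w^*))$, then $\psi=|\Phi'|^{-1/2}$ is convex there. Take $w^*>h_1>h_2>h_3>w_F$, and put $x_i=w_-(v_+(h_i))$ and $s_i=S_+(h_i)$. Then $s_1<s_2<s_3$, and $w^*<x_1<x_2<x_3<\Phi(w^*)$ for small $\eps$. By Lemma~\ref{lem:canard} and \eqref{eq:dist},
\[
\psi(x_i)\approx e^{-s_i/2\eps},\qquad\frac{x_3-x_2}{x_3-x_1}\approx e^{-(s_2-s_1)/\eps}.
\]
Convexity implies $\psi(x_2)\le\frac{x_3-x_2}{x_3-x_1}\psi(x_1)+\psi(x_3)$. The two terms on the right decay at the rates $s_2-s_1/2$ and $s_3/2$, and both rates exceed $s_2/2$. This is impossible for small $\eps$.
\end{proof}

\subsection{Coexistence of chaotic and periodic bursting}

\begin{proof}[Proof of Theorem~\ref{thm:slow}(b)]
In this proof $S_+$ is computed with $w^*=w_F+kd$.

\emph{Step 1: two inequalities.} In both cases $F'$ is convex. Its integral over $[v_-(h),v_+(h)]$ vanishes, so $F'(v_-)+F'(v_+)\ge0$. Also $G(v_-)=h-bv_->h-bv_+=G(v_+)$. Hence
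\begin{equation}\label{eq:rho}
\rho(v_-(h))<\rho(v_+(h))\qquad(h>w_F).
\end{equation}
Next we check that
\begin{equation}\label{eq:balance}
S_-(w_F+d)<S_+(w_F+d).
\end{equation}
This holds for large $k$, because $\rho(v_+(s))\ge1/s$ for large $s$. Now let $F(v)=e^v-v$ and $I\ge0$. For $v<0$ we have $|F'|<1\le G$, so $\rho<1$. For $v>0$, the derivative $\rho'=(e^v-\rho\,(e^v-1-b))/G$ is positive whenever $\rho\le1$. With \eqref{eq:rho}, this gives
\[
\rho(v_-(h))<\min\{\rho(v_+(h)),1\}\le\rho(v_+(h+d)).
\]
Integrating over $w_F<h<w_F+d$ proves \eqref{eq:balance} for every $k\ge2$.

By \eqref{eq:balance}, the unique solution $\bar h$ of $S_-=S_+$ lies in $(w_F+d,w_F+kd)$. Fix $h_0$ with $w_F+d<h_0<\min(\bar h,w_F+2d)$. By \eqref{eq:rho}, $0<S_-'(\bar h)<-S_+'(\bar h)$. So for a small $\delta>0$, the heights $h^\pm=\bar h\pm\delta$ satisfy
\begin{equation}\label{eq:chain}
S_+(h^+)<S_-(h^-)<S_-(h^+)<S_+(h^-)<S_+(h_0).
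\end{equation}

\emph{Step 2: the parameter interval.} Let $c_n=\Phi^n(w^*)$ and $x_0=w_-(v_+(h_0))$. For $v_R$ in a small fixed neighborhood of $v_k$, Lemma~\ref{lem:canard} gives
\[
c_1=w^*+d+o(1),\qquad c_{j+1}=w_F+jd+o(1)\ \ (1\le j\le k),\qquad w^*<x_0<w_c=w^*+o(1).
\]
Thus $c_{k+1}>w_c$ at the left end of the neighborhood, and $c_{k+1}<x_0$ at the right end. There is therefore a compact interval $\Omega$ of reset values on which
\begin{equation}\label{eq:Omega}
x_0\le c_{k+1}\le w_c,
\end{equation}
with $c_{k+1}=w_c$ at one end and $c_{k+1}=x_0$ at the other. Condition \eqref{eq:Omega} forces $v_R=v_k+o(1)$.

\emph{Step 3: a trapping interval.} Assume \eqref{eq:Omega}. For $x\in[w_c,c_1]$ and $1\le j\le k$, we have $\Phi^j(x)=w_F+jd+o(1)$. The iterates with $1\le j<k$ lie on the left branch, where $\Phi'=1+O(\eps)$. So $\Phi^k$ is decreasing on $[w_c,c_1]$, with derivative $(1+o(1))\Phi'$.

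Put $x^\pm=w_-(v_-(h^\pm))$. We have $c_1=w_-(u_1)$, where $u_1\to v_-(w_F+(k+1)d)$. Integrating $w_+'$ from $u_1$ to $v_-(h^\pm)$ gives
\[
\Phi^k(x^\pm)-c_{k+1}\approx e^{-S_-(h^\pm)/\eps}.
\]
On the other hand $0\le w_c-c_{k+1}\le w_c-x_0\approx e^{-S_+(h_0)/\eps}$. By \eqref{eq:chain} and \eqref{eq:dist},
\[
\Phi^k(x^\pm)-w_c\approx e^{-S_-(h^\pm)/\eps},\qquad x^\pm-w_c\approx e^{-S_+(h^\pm)/\eps}.
\]
Using \eqref{eq:chain} again, we see that the decreasing map $\Phi^k$ sends $[x^-,x^+]$ into its interior. Every orbit starting there converges to a cycle of period $k$ or $2k$ with itinerary $(\cR\cL^{k-1})^\infty$.

\emph{Step 4: the entropy changes on $\Omega$.} At the end where $c_{k+1}=w_c$, the map $\Phi^k$ sends $[w_c,c_1]$ into itself. So the neuron fires regular bursts of $k$ spikes.

At the other end, $c_{k+1+j}=h_0+jd+o(1)$ for $1\le j\le k-1$. By the choice of $h_0$, the first of these points to exceed $w^*$ is $c_{2k}$, and it does so by an amount bounded below. The itinerary of $c_1$ therefore begins with $\cR\cL^{k-1}\cR\cL^{k-2}\cR\cL^{k-1}$.

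Suppose $k\ge3$, and put $\Sigma=z+\dots+z^{k-1}$. For $0<z<1$,
\[
\Delta(z)\le1-\Sigma-z^k+z^k\Sigma-z^{2k}(1+\Sigma)+\frac{z^{3k}}{1-z}.
\]
At the root $z=z_k$ of \eqref{eq:zk}, we have $\Sigma=1$, $z^k=2z-1$ and $z<3/4$. The right-hand side then equals $z^{2k}(4z-3)/(1-z)<0$. So $\Delta$ has a zero below $z_k$, and the entropy is larger than at the first end.

Suppose $k=2$. Then $c_2<w^*<c_3<c_4$, so the fixed point $w^f>w^*$ lies in $(c_3,c_4)$. The images of both $[c_2,w^*]$ and $[w^*,w^f]$ under $\Phi^2$ contain $[c_2,w^f]$. The entropy is thus positive, whereas it is zero at the first end.

By Theorem~\ref{thm:neuron}, $\Phi$ is stochastic on a subset of $\Omega$ of positive measure. Step 3 applies at each of these parameters.
\end{proof}

\begin{remark}
In \cite[Section 4.3]{RSTV}, the parameters with $\Phi^{k+1}(w^*)=w^f$ are the candidates for a map without periodic attractors. Take the exponential model with $I\ge0$, $k=2$, small $\eps$, and such a parameter near $v_2$. By Lemma~\ref{lem:canard}, $w^f=w_-(u)$ with $u>v_F$ and $\Gamma(u)=w_F+d+o(1)<h_0$. So \eqref{eq:Omega} holds, and Step 3 shows that this map does have a periodic attractor.
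\end{remark}

\section{Discussion}

Topological and metric chaos are different properties of a single map, but Theorem~\ref{thm:main} shows that they are tied together in families: entropy cannot be created along an admissible path without creating observable chaos. The hypothesis concerns only the two ends of the path. For unimodal maps it can be certified, through F4, by finitely many symbols of two critical itineraries. The theorem is thus suited to return maps of differential equations, which have no closed form.

For adaptive integrate-and-fire neurons without equilibria, metric chaos is therefore an unavoidable part of spike adding beyond two spikes, at every ratio of timescales. Theorem~\ref{thm:slow} shows that the chaotic attractor need not attract almost every initial condition. At the parameters of Theorem~\ref{thm:slow}(b), the same neuron bursts periodically or chaotically depending on its initial state. The adaptation map then has a periodic attractor that does not attract the critical point. It is consequently not conjugate to a logistic map, a question raised in \cite{RSTV}.

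Several problems remain. Our lower bound on the measure of the stochastic set is not explicit, and we make no claim about Lebesgue density points. For multimodal maps, we do not know whether the countability condition can be dropped. It is used only in Step 3 of Lemma~\ref{lem:homoclinic}, and without it the rescaled maps can have degree higher than two. Finally, smooth bursting models have dissipative return maps of dimension at least two. It would be interesting to know whether the counting argument of Lemma~\ref{lem:survive} can replace transversality there as well.

\end{document}
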